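\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\newtheorem*{TeoA}{Theorem A}
\newtheorem*{TeoB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{DefProp}{Proposition/Definition}
\newtheorem*{Problem}{Hochster's lifting problem}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Rem}[Teo]{Remark}
\newtheorem{Question}[Teo]{Question}
\newtheorem{Notation}[Teo]{Notation}
\numberwithin{equation}{Teo}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
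\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\surj}{\twoheadrightarrow}

\begin{document}

\title[Set-theoretic lifting to characteristic zero]{Singularities that do not lift to characteristic zero, even up to nilpotents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B=k[[x_1,\ldots,x_n]]/P$ be a domain, where $k$ is an algebraically closed field of characteristic $p>0$. Hochster's lifting problem asks for a module with support $\cV(P)$ that lifts to $W(k)[[x_1,\ldots,x_n]]$. We show that the answer depends only on $B$, that it is positive when $\dim B\leq 2$, and that it is negative for some $B$ in every dimension at least three. For these rings, no nilpotent thickening of any finite extension lifts to characteristic zero. The basic example is the cone over a smooth projective surface that is not dominated by the special fiber of any flat proper scheme over a discrete valuation ring of mixed characteristic, however singular or nonreduced that fiber is.
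\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $(T,\fm)$ be a complete regular local ring, let $t\in\fm\setminus\fm^2$, and let $R=T/tT$. A finitely generated $R$-module \emph{lifts} to $T$ if it has the form $M/tM$, where $M$ is a finitely generated $T$-module on which $t$ is a nonzerodivisor. If $T$ contains a field, then $T\cong R[[t]]$ and every module lifts. Grothendieck asked whether the same holds in mixed characteristic, and Hochster gave a counterexample \cite{Hoc75}. One motivation for the question was Serre's positivity conjecture, and for that purpose only the support of a module matters. This left the following question (see \cite{Hoc75} and \cite[Section 1]{Dao07}).

\begin{Problem}
Given a prime ideal $P$ of $R$, is there an $R$-module with support $\cV(P)$ that lifts to $T$?
\end{Problem}

Serre's conjecture has recently been proved by other methods \cite{OAI26,Ma26}. We are concerned with the case $t=p$ of the lifting problem. There it asks whether a singularity of characteristic $p$ can be lifted to characteristic zero once we are allowed to thicken it. Hochster's obstruction applies to a fixed module, and Dao's refinement of it applies to all modules with a fixed annihilator \cite{Dao07}. The weaker notion of Serre lifting, due to KC and Soto Levins, also keeps the module fixed \cite{KS24}. None of these controls all modules with a given support, and we know of no earlier prime for which the answer was shown to be negative when $t=p$.

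There is a parallel history for projective varieties. Serre found smooth projective varieties that do not lift \cite{Ser61}. Van Dobben de Bruyn constructed a surface that is not dominated by any \emph{smooth} proper variety that lifts \cite{vDdB21}; this is the closest predecessor of our results. Further obstructions to lifting smooth varieties come from fundamental groups \cite{ESS} and from the $\ell$-adic cohomology ring \cite{HZ26}. These theorems rely on good reduction, and so they do not apply to nonreduced special fibers. Nor do they apply to lifts of the local ring of a cone, which need not be graded.

\subsection{Aim and Main Results}

Our aim is to determine the dimensions in which Hochster's lifting problem for $t=p$ has a positive answer. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $V=W(k)$ is its ring of Witt vectors. We first observe that the problem is intrinsic.

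\begin{DefProp}[\ref{Indep}, \ref{DefLift}]
Let $B$ be a complete local domain of characteristic $p$ with residue field $k$. Write $B=S/P$, where $S=V[[x_1,\ldots,x_n]]$. The following conditions are equivalent, and in particular do not depend on the presentation.
\begin{itemize}
\item There is a finitely generated $S$-module $M$ on which $p$ is a nonzerodivisor, with $\Supp(M/pM)=\cV(P)$.
\item There are a complete local ring $A$, in which $p$ is a nonzerodivisor and a nonunit, and a finite injective homomorphism $B\to(A/pA)_\red$.
\end{itemize}
When they hold, we say that $B$ \emph{lifts set-theoretically}.
\end{DefProp}

\begin{TeoA}[\ref{DimTwo}, \ref{MainLocal}]
Every complete local domain of characteristic $p$ with residue field $k$ and dimension at most two lifts set-theoretically. For every $d\geq3$, there is a normal one of dimension $d$ that does not. For $d=3$, it can be chosen to have an isolated singularity.
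\end{TeoA}

No restriction is placed on the ring $A$: it may be ramified over $V$, and $A/pA$ may be reducible and nonreduced. The three-dimensional example is a cone over the surface in our second theorem.

\begin{TeoB}[\ref{MainGlobal}]
There is a smooth projective surface $X$ over $k$ with the following property. If $\cZ$ is a flat proper scheme over a discrete valuation ring of characteristic zero with residue field $k$, then there is no surjective $k$-morphism $(\cZ_k)_\red\to X$.
\end{TeoB}

This removes every hypothesis on the special fiber from van Dobben de Bruyn's theorem, for a different surface (see Remark \ref{Compare}). From his work we take the idea of playing the endomorphisms of a supersingular abelian variety against maps to curves of genus at least two. We do not lift these maps, as he does. Our obstruction uses only cup products of classes of degree one.

One step in our proof of Theorem A resembles the work of N\'u\~nez-Betancourt and Witt on Lyubeznik numbers \cite{NW}. They present a ring of characteristic $p$ as a quotient of $V[[x_1,\ldots,x_n]]$, and compare local cohomology before and after reduction modulo $p$. Building on \cite{SW11}, they detect the discrepancy with Bockstein homomorphisms, and in their example it is concentrated at the maximal ideal. We consider a hypothetical lift $A$ of the cone over $X$. The Bockstein homomorphisms need not vanish, but they all land in a single submodule of finite length of a local cohomology module (Lemma \ref{Bock}). As a consequence, the \'etale covers of $X$ spread out over $\Spec A$, away from finitely many curves.

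An intersection calculation then shows that the singularity of the cone survives at a point of characteristic zero, and that an exceptional divisor over this point inherits enough of the cohomology of $X$ to contradict Hodge theory. The principle that topology can force a singularity to persist in every deformation goes back to Hartshorne \cite{Har74}.

\subsection{Outline}

Section \ref{Prelim} collects the facts on local and \'etale cohomology that we use. In Section \ref{SecDef}, we define set-theoretic lifting and construct a regular model of a lift. Section \ref{SecBock} treats the Bockstein homomorphisms. In Section \ref{SecReal}, we pass from a lift of a cone to a complex projective surface. Section \ref{SecPos} proves that rings of dimension at most two lift, and Section \ref{SecEx} constructs the example.

\section{Preliminaries}\label{Prelim}

Local rings are Noetherian, and $\cV(I)$ denotes the closed set defined by an ideal $I$.

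\subsection{Local duality}\label{Duality}

Let $(S,\fm)$ be the ring $V[[x_1,\ldots,x_n]]$, and let $U$ be its punctured spectrum. For a finitely generated $S$-module $M$, set
\[
\omega^i(M)=\Ext^{n+1-i}_S(M,S).
\]
By local duality, $\omega^i(M)$ is Matlis dual to $H^i_\fm(M)$. Moreover, if $\fq$ is a prime with $\dim S/\fq=\delta$, then $\omega^i(M)_\fq=0$ if and only if $H^{i-\delta}_{\fq S_\fq}(M_\fq)=0$ \cite[Section 3.5]{BH}. The cokernel of $M\to H^0(U,\widetilde M)$ is $H^1_\fm(M)$, and $H^1(U,\widetilde M)=H^2_\fm(M)$.

\subsection{\'Etale cohomology}\label{Etale}

Fix a prime $\ell\neq p$ and an embedding $\QQ_\ell\subseteq\CC$. Since $V$ contains all roots of unity of $\ell$-power order, we choose a compatible system of them and omit Tate twists. Cohomology with coefficients in $\ZZ_\ell$ means the inverse limit of the groups with coefficients in $\ZZ/\ell^m$. We write $c_1(D)$ for $c_1(\cO(D))$. We use the following standard facts.

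\begin{enumerate}
\item[(E1)] The category of finite \'etale covers of a scheme is unchanged by a nilpotent thickening. For a regular scheme, it is unchanged by removing a closed subset of codimension at least two \cite{SGA1,SGA2}.

\item[(E2)] For a connected Noetherian scheme $T$, the maps $H^i(\pi_1(T),\ZZ/\ell^m)\to H^i(T,\ZZ/\ell^m)$ respect cup products. They are bijective for $i=1$ and injective for $i=2$. If $T$ is normal, a class in $H^1$ is determined by its restriction to the generic point.

\item[(E3)] Let $Y$ be projective over a complete local $V$-algebra with residue field $k$. The groups $H^i(Y,\ZZ/\ell^m)$ are those of the closed fiber, and so are finite \cite{SGA4}. Suppose that $Y$ is regular, and let $Y^\circ$ be the complement of distinct prime divisors $D_1,\ldots,D_r$. By purity \cite{Fuj02}, with coefficients in $\ZZ/\ell^m$ there is an exact sequence
\[
0\to H^1(Y)\to H^1(Y^\circ)\to(\ZZ/\ell^m)^r\to H^2(Y)\to H^2(Y^\circ),
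\]
in which the $j$th basis vector maps to $c_1(D_j)$.

\item[(E4)] An $r$-cycle $\Gamma$ on a projective scheme over an algebraically closed field defines a linear form $\int_\Gamma$ on $H^{2r}(-,\QQ_\ell)$, compatible with pushforward of cycles. If $\Gamma$ is integral and $s$ is a nonzero rational section of a line bundle $\mathcal L$ on $\Gamma$, then $\int_\Gamma c_1(\mathcal L)\,\xi=\int_{\Div s}\xi$ \cite{Lau76}.

\item[(E5)] Let $D$ be flat and projective, of pure relative dimension $r$, over a complete discrete valuation ring with residue field $k$ and fraction field $K$. For $\xi\in H^{2r}(D,\QQ_\ell)$, we have $\int_{D_k}\xi=\int_{D_{\overline K}}\xi$, where the fibers are regarded as cycles \cite[XVIII, 2.9]{SGA4}.

\item[(E6)] Let $Z_0$ be a smooth projective variety over an algebraically closed field of characteristic zero, with finitely many line bundles. There are a smooth complex projective variety $Z$ and a ring isomorphism $H^*(Z_0,\QQ_\ell)\otimes_{\QQ_\ell}\CC\cong H^*(Z,\CC)$ that takes the Chern classes of these bundles into $H^{1,1}(Z)$. Indeed, descend the data to a countable algebraically closed subfield, embed it in $\CC$, and apply the comparison theorem \cite{SGA4}.
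\end{enumerate}

\section{Definition and properties}\label{SecDef}

In this section, $B$ is a complete local domain of characteristic $p$ with residue field $k$. A \emph{presentation} of $B$ is a surjection $S=V[[x_1,\ldots,x_n]]\surj B$. We denote its kernel, which contains $p$, by $P$.

\begin{Prop}\label{Indep}
For any presentation of $B$, the following are equivalent.
\begin{itemize}
\item[\rm(i)] There is a finitely generated $S$-module $M$ on which $p$ is a nonzerodivisor, with $\Supp(M/pM)=\cV(P)$.
\item[\rm(ii)] There is a prime ideal $Q$ of $S$ such that $p\notin Q$ and $\sqrt{Q+pS}=P$.
\item[\rm(iii)] There are a complete local ring $A$, in which $p$ is a nonzerodivisor and a nonunit, and a finite injective homomorphism $B\to(A/pA)_\red$.
\end{itemize}
\end{Prop}

\begin{proof}
Assume (i). Then $\dim M=\dim B+1$. Let $Q$ be a minimal prime of $M$ with $\dim S/Q=\dim M$. Since $Q$ is associated to $M$, we have $p\notin Q$. The set $\cV(Q+pS)$ has dimension $\dim B$ and lies in the irreducible set $\cV(P)$, so the two are equal. This gives (ii). For (ii)$\Rightarrow$(iii), take $A=S/Q$.

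Assume (iii). The composite $S\to B\to(A/pA)_\red$ is finite, so it is local and induces an isomorphism of residue fields. Since $k$ is perfect, this isomorphism lifts uniquely to a local homomorphism from $V$ to each of $A$ and $(A/pA)_\red$. Lifting the images of the $x_i$, we obtain a homomorphism $S\to A$ that lifts the composite. The maximal ideal of $S$ generates an ideal of finite colength in $A$, so $A$ is a finitely generated $S$-module. By lying over, $\Supp_S(A/pA)=\cV(P)$. Thus $M=A$ satisfies (i).
\end{proof}

\begin{Def}\label{DefLift}
We say that $B$ \emph{lifts set-theoretically} if it satisfies the conditions of Proposition \ref{Indep}. By condition (iii), this depends only on $B$.
\end{Def}

\begin{Cor}\label{Descent}
If a module-finite extension domain of $B$ lifts set-theoretically, or if $B[[y_1,\ldots,y_m]]$ does, then so does $B$.
\end{Cor}

\begin{proof}
The first case is clear from (iii). In the second, let $Q'\subseteq S[[y]]$ be as in (ii), so that $\dim S[[y]]/Q'=\dim B+m+1$. The image of $Q'$ in $S=S[[y]]/(y)$ lies in a prime $Q$ with $\dim S/Q\geq\dim B+1$, and $\cV(Q+pS)\subseteq\cV(P)$. Comparing dimensions shows that $Q$ satisfies (ii).
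\end{proof}

We will need a regular model of a lift. Since de Jong's theorem concerns schemes of finite type, we first make the lift algebraic.

\begin{Lemma}\label{Model}
Suppose that $\dim B=d\geq1$, that $P$ is generated by polynomials, and that $B$ lifts set-theoretically. Then there are a complete normal local domain $A$ of dimension $d+1$, a finite homomorphism $S\to A$, and a projective birational morphism $\pi:Y\to\Spec A$ such that
\begin{itemize}
\item[\rm(i)] $p\neq0$ in $A$, and $PA\subseteq\sqrt{pA}$;
\item[\rm(ii)] $Y$ is regular and integral, and each irreducible component of $\cV(p)\subseteq Y$, with its reduced structure, is regular;
\item[\rm(iii)] the ideal $(x_1,\ldots,x_n)\cO_Y$ is invertible.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $S^h$ be the Henselization of $V[x]$ at $(p,x)$. Let $q_1,\ldots,q_s$ be polynomials generating $P$. They generate the prime $P^h=P\cap S^h$ of $S^h$.

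Take $Q=(f_1,\ldots,f_e)$ as in Proposition \ref{Indep}(ii), and set $c=\height Q=\height P-1$. Choose a regular sequence $y_1,\ldots,y_c$ in $Q$. As $Q$ is associated to $(y)$, there is $z\notin(y)$ with $zQ\subseteq(y)$. For some $b$, we have
\begin{equation}\label{Eqs}
zf_i\in(y_1,\ldots,y_c),\qquad q_j^b\in(p,f_1,\ldots,f_e)\qquad\text{for all }i,j.
\end{equation}
Regard these as polynomial equations in $z$, the $f_i$, the $y_i$, and the coefficients. By Artin approximation \cite[Theorem 1.10]{Art69}, they have a solution $z',f',y'$ in $S^h$ that agrees with the given one modulo any prescribed power $\fm^a$. Take $a$ so large that $z\notin(y)+\fm^a$, and that $\fm^a$ lies in $\fm$ times the ideal of a system of parameters extending $y$. Then $y'$ is a regular sequence and $z'\notin(y')$.

By \eqref{Eqs}, the ideal $(f')$ consists of zerodivisors on $S^h/(y')$. It therefore lies in an associated prime $Q'$ of $(y')$, which has height $c$. Also $\sqrt{Q'+pS^h}\supseteq P^h$, and $P^h$ has height $c+1$. Hence $p\notin Q'$ and $\sqrt{Q'+pS^h}=P^h$.

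Now $S^h/Q'$ is the Henselization, at a closed point $w$ of the special fiber, of an integral affine scheme $W_0$ that is flat and of finite type over $V[x]/(Q'\cap V[x])$ or, what is all we need, of finite type over $V[x]$ and flat over $V$. Let $W_1$ be the blow-up of $W_0$ along $(x)$. By \cite[Theorem 6.5]{dJ96}, there is an alteration $W_2\to W_1$ such that $W_2$ is open in a projective, strictly semistable scheme over a finite extension of $V$. In particular, $W_2$ and the reduced components of its special fiber are regular, and $W_2\to W_0$ is projective.

Let $W_2\to W_3\to W_0$ be the Stein factorization. Then $W_3$ is normal and finite over $W_0$, and $W_2\to W_3$ is birational. Let $A$ be the completed local ring of $W_3$ at a point over $w$, and set $Y=W_2\times_{W_3}\Spec A$. By excellence, $\Spec A\to W_3$ is a regular morphism. Hence $A$ is normal, and $Y$ and the components of $\cV(p)$ are regular. Since $H^0(Y,\cO_Y)=A$, the scheme $Y$ is connected, and so integral. Finally, $A$ is finite over $S/Q'S$ and has the same dimension $d+1$. The remaining assertions hold by construction.
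\end{proof}

\section{Bockstein homomorphisms and the extension of \'etale covers}\label{SecBock}

\begin{Notation}\label{NotA}
In this section, $(A,\fm)$ is a complete normal local domain of dimension at least four, with residue field $k$, in which $p\neq0$. We write $A$ as a quotient of a power series ring over $V$, and define $\omega^i$ as in Subsection \ref{Duality}. Let $U$ be the punctured spectrum of $A$, and let $U_a\subseteq U$ be the closed subscheme defined by $p^a$. Fix locally free sheaves $\cE_a$ of finite rank on $U_a$, for $a\geq1$, with isomorphisms $\cE_{a+1}/p^a\cE_{a+1}\cong\cE_a$. Set $\Gamma_a=H^0(U,\cE_a)$.
\end{Notation}

For all $a,b\geq1$, there is an exact sequence
\[
0\to\cE_b\xrightarrow{\ p^a\ }\cE_{a+b}\to\cE_a\to0.
\]
For $b=1$, its connecting map is the \emph{Bockstein homomorphism} $\partial_a:\Gamma_a\to H^1(U,\cE_1)$. The target is a local cohomology module, and it need not have finite length.

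\begin{Lemma}\label{Bock}
The $A$-module $\Gamma_1$ is finitely generated, and there is a submodule of $H^1(U,\cE_1)$ of finite length that contains $\IM\partial_a$ for every $a$.
\end{Lemma}

\begin{proof}
Let $i\leq3$, and let $\fq$ be a prime of $A$ with $\delta=\dim A/\fq\geq i-1$. Then $i-\delta\leq1$ and $i-\delta<\dim A_\fq$. Since $A$ satisfies Serre's condition $(S_2)$, we get $\omega^i(A)_\fq=0$. Hence $\omega^1(A)=0$, the module $\omega^2(A)$ has finite length, and $\dim\omega^3(A)\leq1$. In particular, $\omega^3(A)_\fq$ has finite length for every $\fq\in U_1$, and vanishes for all but finitely many such $\fq$. Choose $c$ so that $p^c$ kills all of these localizations.

Multiplication by $p^a$ on $A$ gives exact sequences
\[
0\to\omega^{i+1}(A)/p^a\omega^{i+1}(A)\to\omega^i(A/p^aA)\to\Ann_{\omega^i(A)}p^a\to0.
\]
For $i=1$, we see that $\omega^1(A/pA)$ vanishes on $U$. For $i=2$, the left map is an isomorphism on $U$. The surjection $A/p^{c+1}A\to A/pA$ induces a map $\omega^2(A/pA)\to\omega^2(A/p^{c+1}A)$, which on the left terms is multiplication by $p^c$. This map therefore vanishes on $U$.

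Since $U$ is quasi-affine, we may choose finitely generated submodules $M_{c+1}\subseteq\Gamma_{c+1}$ and $M_1\subseteq\Gamma_1$ that restrict to $\cE_{c+1}$ and $\cE_1$ on $U$, and such that $M_{c+1}$ maps into $M_1$. At each prime in $U$, the map $M_{c+1}\to M_1$ is isomorphic to a direct sum of copies of $A/p^{c+1}A\to A/pA$. So $\omega^1(M_1)$ and the image of $\omega^2(M_1)\to\omega^2(M_{c+1})$ have finite length. By duality, $H^1_\fm(M_1)$ has finite length, which shows that $\Gamma_1$ is finitely generated. Likewise, the image of
\[
H^1(U,\cE_{c+1})\to H^1(U,\cE_1)
\]
has finite length. Finally, the sequence $0\to\cE_{c+1}\to\cE_{a+c+1}\to\cE_a\to0$ maps to the sequence defining $\partial_a$, by the identity on $\cE_a$. Thus $\partial_a$ factors through the displayed map.
\end{proof}

\begin{Lemma}\label{Algebraize}
The $A$-module $M=\varprojlim\Gamma_a$ is finitely generated, $p$ is a nonzerodivisor on it, and $M/pM$ restricts to $\cE_1$ on $U$.
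\end{Lemma}

\begin{proof}
Taking the limit over $b$ of $0\to\Gamma_b\to\Gamma_{a+b}\to\Gamma_a$ shows that $p$ is a nonzerodivisor on $M$ and that $\Ker(M\to\Gamma_a)=p^aM$. So $M$ is $p$-adically separated, and $M/pM\subseteq\Gamma_1$ is finitely generated. Since $A$ is $p$-adically complete, $M$ is finitely generated. It remains to show that $M$ generates $\cE_1$.

For $a\geq b$ and $t\in\Gamma_b$, we have $\partial_a(p^{a-b}t)=\partial_b(t)$. The modules $\IM\partial_a$ thus form an ascending chain. By Lemma \ref{Bock}, there is $b$ with $\IM\partial_a=\IM\partial_b$ for all $a\geq b$.

Take any $s_{b+1}\in\Gamma_{b+1}$. Given $s_a\in\Gamma_a$ with $a>b$, choose $t\in\Gamma_b$ with $\partial_b(t)=\partial_a(s_a)$. Then $s_a-p^{a-b}t$ lifts to some $s_{a+1}\in\Gamma_{a+1}$. The elements $s_{a+1}$ and $s_a$ have the same image in $\Gamma_{a-b}$. These images define an element of $M$ that agrees with $s_{b+1}$ in $\Gamma_1$. Since $\Gamma_{b+1}$ generates $\cE_{b+1}$, we conclude that $M$ generates $\cE_1$.
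\end{proof}

\begin{Prop}\label{Covers}
There is a contravariant functor $T\mapsto M(T)$, from finite \'etale covers of $(U_1)_\red$ to finite $A$-algebras, such that $\Spec M(T)$ is \'etale over an open neighborhood of $U_1$ and restricts to $T$ over $(U_1)_\red$, functorially in $T$.
\end{Prop}

\begin{proof}
By (E1), $T$ extends uniquely to finite \'etale covers $T_a\to U_a$. Apply Lemma \ref{Algebraize} to the direct images of the $\cO_{T_a}$, and set $M(T)=\varprojlim H^0(T_a,\cO_{T_a})$. Its spectrum restricts to $T_1$ over $U_1$. Since $p$ is a nonzerodivisor on $A$ and on $M(T)$, it is flat over each point of $U_1$, and hence \'etale there.
\end{proof}

\begin{Rem}
Proposition \ref{Covers} is not new. It is a local Lefschetz theorem, due to Grothendieck under depth hypotheses \cite{SGA2}. A version for rings satisfying $(S_2)$ is in the chapter on fundamental groups of \cite{Stacks}; see also \cite{BdJ14} for line bundles. We have included the argument with Bockstein homomorphisms because it is short, and because we have no control over the depth of $A/pA$.
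\end{Rem}

\section{Existence of a complex realization}\label{SecReal}

\begin{Notation}\label{NotX}
Let $X$ be a smooth connected projective surface over $k$, with a finite surjective morphism $g:X\to J$ to an abelian surface. Set $H=H^1(X,\QQ_\ell)$, and let $N=g^*H^1(J,\QQ_\ell)\subseteq H$, a subspace of dimension four.

Let $L$ be the pullback of an ample line bundle on $J$. After passing to a power, we assume that $\bigoplus_mH^0(X,L^m)$ is generated by a basis $x_1,\ldots,x_n$ of $H^0(X,L)$, so that $X\subseteq\PP^{n-1}_k$. Let $B$ be the completion of this ring at its homogeneous maximal ideal, presented using the $x_i$. It is a normal domain of dimension three with an isolated singularity. Its punctured spectrum $U_B$ maps to $X$, and $L$ becomes trivial on $U_B$.

Since $H^*(J,\QQ_\ell)$ is an exterior algebra on $H^1$, there is $\lambda\in\bigwedge^2N$ that maps to $c_1(L)$. In $\bigwedge^*N$, we have $\lambda^3=0$, and $\lambda^2$ spans $\bigwedge^4N$.
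\end{Notation}

\begin{Def}\label{DefReal}
A \emph{complex realization} of $(X,g)$ is a smooth connected complex projective variety $Z$, together with a $\QQ_\ell$-linear map $H\to H^1(Z,\CC)$, such that the induced ring homomorphism $\bigwedge^*H\to H^*(Z,\CC)$
\begin{itemize}
\item[(i)] takes the kernel of $\bigwedge^2H\to H^2(X,\QQ_\ell)$ into $H^{1,1}(Z)$, and
\item[(ii)] does not kill $\lambda^2$.
\end{itemize}
\end{Def}

We first show that a global lift gives a realization.

\begin{Prop}\label{GlobalReal}
Let $\cZ$ be flat and proper over a discrete valuation ring of characteristic zero with residue field $k$. If there is a surjective $k$-morphism $(\cZ_k)_\red\to X$, then $(X,g)$ has a complex realization.
\end{Prop}

\begin{proof}
We may assume that the valuation ring is complete; let $K$ be its fraction field. Some component of $\cZ_k$ maps onto $X$. Passing to a component of $\cZ$ that contains it, and applying Chow's lemma, we may assume that $\cZ$ is integral and projective, of relative dimension $r\geq2$. With coefficients in $\QQ_\ell$, we have ring homomorphisms
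\[
H^*(X)\to H^*(\cZ_k)\cong H^*(\cZ)\to H^*(\cZ_{\overline K}).
\]
Let $\eta$ be the class of an ample line bundle on $\cZ$. The integral of $c_1(L)^2\eta^{r-2}$ over a component of $\cZ_k$ is nonnegative, and it is positive if the component maps onto $X$. By (E5), the image of $c_1(L)^2$ is nonzero on a resolution of some reduced component of $\cZ_{\overline K}$. Now apply (E6). The kernel in Definition \ref{DefReal}(i) maps to zero.
\end{proof}

The local statement takes more work, because a lift of $B$ has no evident map to a projective scheme that lifts $X$.

\begin{Notation}\label{NotY}
Suppose that $B$ lifts set-theoretically. Take $\pi:Y\to\Spec A$ as in Lemma \ref{Model}. Then $\dim A=4$, and Notation \ref{NotA} applies. The finite map $B\to(A/pA)_\red$ gives a morphism $(U_1)_\red\to U_B$.

Call a prime divisor of $Y$ \emph{contracted} if it maps to $\fm$. Call it \emph{horizontal} if its image is $\cV(\fq)$, where $\dim A/\fq=1$ and $p\notin\fq$. Divisors of both kinds are exceptional for $\pi$, so there are finitely many. Call them $D_1,\ldots,D_r$, and set $Y^\circ=Y\setminus\bigcup D_j$. By the dimension formula, a contracted divisor is a projective threefold over $k$. A horizontal divisor is flat and projective over $V$, of relative dimension two, because $A/\fq$ is finite over $V$.

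Write $\Div(p)=\sum_Gm_GG$, where $G$ runs over the components of $\cV(p)\subseteq Y$. Write $(x_1,\ldots,x_n)\cO_Y=\cO_Y(-F)$. If $G$ is not contracted, then its generic point lies in $Y^\circ$ and maps to $U_1$. In this case, $F_G=F|_G$ is an effective Cartier divisor whose support is the closed fiber of $G$. The $x_i$ then define a morphism $\psi_G:G\to X$ with $\psi_G^*L\cong\cO_G(-F_G)$. At the generic point, it agrees with $(U_1)_\red\to U_B\to X$.
\end{Notation}

The next statement is a form of the usual negativity lemma.

\begin{Lemma}\label{Neg}
The classes $c_1(D_1),\ldots,c_1(D_r)$ are linearly independent in $H^2(Y,\QQ_\ell)$.
\end{Lemma}

\begin{proof}
Suppose not. Integrating a relation over the curves in the closed fiber gives a system of linear equations with integer coefficients that has a nonzero solution over $\QQ_\ell$, and hence over $\ZZ$. So there is a nonzero divisor $D=\sum e_jD_j$ of degree zero on all these curves.

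Since $\pi$ is birational and $\Spec A$ is affine, every line bundle on $Y$ has a nonzero section. Thus there is an effective divisor $D'$ such that $-D'$ is ample. Let $e'_j$ be its coefficient along $D_j$. For every $m\in\ZZ$, the divisor $mD-D'$ is ample on the closed fiber, as ampleness is a numerical property. It is therefore ample on $Y$ \cite[4.7.1]{EGA3}.

Fix $j$. For some $t>0$, there is a rational function $\varphi$ such that $\Div\varphi+t(mD-D')$ is effective and does not contain $D_j$. Then $\varphi$ has no poles along nonexceptional divisors, so $\varphi\in A$ by normality. Hence its order along $D_j$, which is $t(e'_j-me_j)$, is nonnegative. This holds for all $m\in\ZZ$, so $e_j=0$. As $j$ was arbitrary, we have a contradiction.
\end{proof}

\begin{Lemma}\label{Extend}
There is a linear map $\iota:H\to H^1(Y,\QQ_\ell)$ with the following properties, where $\iota$ also denotes the induced ring homomorphism $\bigwedge^*H\to H^*(Y,\QQ_\ell)$.
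\begin{itemize}
\item[\rm(i)] If $G$ is not contracted, then $\iota(a)|_G=\psi_G^*a$ for all $a\in H$.
\item[\rm(ii)] If the image of $\kappa\in\bigwedge^2H$ in $H^2(X,\QQ_\ell)$ lies in $\QQ_\ell\,c_1(L)$, then $\iota(\kappa)$ lies in the span of the $c_1(D_j)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Take a finite \'etale cover $T$ of $U_B$, pull it back to $(U_1)_\red$, and apply Proposition \ref{Covers}. We obtain a finite scheme over $\Spec A$ that is \'etale outside a closed set $\Sigma_T$ with $\Sigma_T\cap\cV(p)\subseteq\{\fm\}$. Thus $\dim\Sigma_T\leq1$, and a prime divisor of $Y$ that maps into $\Sigma_T$ is one of the $D_j$. By (E1), the pullback of this finite scheme to $Y^\circ\setminus\pi^{-1}(\Sigma_T)$ extends uniquely to a finite \'etale cover $\Psi(T)$ of $Y^\circ$.

The construction is functorial. For each $G$ that is not contracted, the restriction of $\Psi(T)$ to the generic point of $G$ is naturally the pullback of $T$. Such a $G$ exists, so $\Psi$ is compatible with suitable fiber functors. It is therefore induced by a continuous homomorphism
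\[
\rho:\pi_1(Y^\circ)\to\pi_1(U_B).
\]
Composing $\rho$ with $\pi_1(U_B)\to\pi_1(X)$ gives a linear map $H^1(X,\ZZ_\ell)\to H^1(Y^\circ,\ZZ_\ell)$. The first four terms of the sequence in (E3) are finite, so it remains exact in the limit over $m$. Lemma \ref{Neg} then shows that $H^1(Y,\ZZ_\ell)=H^1(Y^\circ,\ZZ_\ell)$. This defines $\iota$. The two classes in (i) agree at the generic point of the regular scheme $G$, so they are equal by (E2).

For (ii), after scaling we may write $\kappa=\sum a_s\wedge b_s$, where $a_s,b_s\in H^1(X,\ZZ_\ell)$ and $\sum a_sb_s\in\ZZ_\ell\,c_1(L)$ in $H^2(X,\ZZ_\ell)$. This sum of cup products vanishes in $H^2(U_B,\ZZ/\ell^m)$ for every $m$. By (E2), it already vanishes in $H^2(\pi_1(U_B),\ZZ/\ell^m)$. Pulling back along $\rho$ shows that $\iota(\kappa)$ vanishes in $H^2(Y^\circ,\ZZ/\ell^m)$ for every $m$. Now (ii) follows from (E3).
\end{proof}

\begin{Lemma}\label{Persist}
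Let $K$ be the fraction field of $V$, and set $\theta=\iota(\lambda)$. There is a horizontal divisor $D_j$ such that $\int_{(D_j)_{\overline K}}\theta^2\neq0$.
\end{Lemma}

\begin{proof}
By Lemma \ref{Extend}(ii), we may write $\theta=\sum_ja_jc_1(D_j)$ with $a_j\in\QQ_\ell$. Also $\theta^3=0$, since $\lambda^3=0$. If $G$ is a component of $\cV(p)$ and $G\neq D_j$, then $G\cap D_j$ is a two-dimensional cycle in the closed fiber of $Y$. Define
\[
\langle G,D_j\rangle=\int_{G\cap D_j}\theta^2\quad\text{if }G\neq D_j,\qquad
\langle G,D_j\rangle=\int_Gc_1(G)\,\theta^2\quad\text{if }G=D_j.
\]
We compute $I=\sum_{G,j}m_Ga_j\langle G,D_j\rangle$ in two ways.

First fix $j$. If $D_j$ is contracted, then (E4) gives
\[
\sum_Gm_G\langle G,D_j\rangle=\int_{D_j}c_1(\Div p)\,\theta^2=0.
\]
If $D_j$ is horizontal, then $\sum_Gm_G(G\cap D_j)$ is the cycle of its special fiber. By (E5),
\begin{equation}\label{First}
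I=\sum_{D_j\text{ horizontal}}a_j\int_{(D_j)_{\overline K}}\theta^2.
\end{equation}

Now fix $G$. If $G$ is contracted, then $\sum_ja_j\langle G,D_j\rangle=\int_G\theta^3=0$. Suppose that $G$ is not contracted, and set $\Delta=\sum_ja_jD_j|_G$. This is a divisor on $G$ with coefficients in $\QQ_\ell$, supported in the closed fiber. By Lemma \ref{Extend}(i),
\[
c_1(\Delta)=\theta|_G=\psi_G^*c_1(L)=-c_1(F_G).
\]
For prime divisors $\Gamma,\Gamma'$ of the regular scheme $G$ that lie in the closed fiber, we have $\int_\Gamma c_1(\Gamma')\theta=\int_{\Gamma'}c_1(\Gamma)\theta$. Indeed, if $\Gamma\neq\Gamma'$, both sides equal $\int_{\Gamma\cap\Gamma'}\theta$. By bilinearity,
\[
\sum_ja_j\langle G,D_j\rangle=\int_\Delta\theta^2
=-\int_\Delta c_1(F_G)\,\theta
=-\int_{F_G}c_1(\Delta)\,\theta
=-\int_{F_G}\psi_G^*c_1(L)^2.
\]
The last integral is a nonnegative integer, because $F_G$ is effective and $L$ is ample.

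It is positive for some $G$. To see this, let $G$ be the strict transform of a component of $\cV(p)\subseteq\Spec A$. That component has dimension three and is finite over $\Spec B$, so it maps onto $\Spec B$. The proper morphism $G\to\Spec B\times_kX$ therefore has as its image the blow-up of $\Spec B$ at the closed point, whose closed fiber is $X$. So some component of $F_G$ maps onto $X$.

We conclude that $I$ is a negative integer, and the lemma follows from \eqref{First}.
\end{proof}

\begin{Teo}\label{LocalReal}
With Notation \ref{NotX}, if $B$ lifts set-theoretically, then $(X,g)$ has a complex realization.
\end{Teo}

\begin{proof}
By Lemma \ref{Persist}, there is a reduced component of some $(D_j)_{\overline K}$ over which the integral of $\theta^2$ is nonzero. Let $Z_0$ be a projective resolution of this component. Pull back $\iota$ and the line bundles $\cO_Y(D_1),\ldots,\cO_Y(D_r)$ to $Z_0$, and apply (E6). Condition (i) of Definition \ref{DefReal} follows from Lemma \ref{Extend}(ii). Condition (ii) holds because $\int_{Z_0}\theta^2\neq0$.
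\end{proof}

\section{Rings that lift set-theoretically}\label{SecPos}

In dimension two, we deform a resolution and blow it back down, as in \cite{Art74,Wah76}. The result need not be a deformation of the original ring, but the Frobenius map makes up the difference.

\begin{Teo}\label{DimTwo}
Let $B$ be a complete local domain of characteristic $p$ with residue field $k$. If $\dim B\leq2$, then $B$ lifts set-theoretically.
\end{Teo}

\begin{proof}
By Corollary \ref{Descent}, we may assume that $B$ is normal. If $B$ is regular, then it is a power series ring over $k$, and it lifts. Otherwise, $B$ is a two-dimensional isolated singularity. By \cite[Theorem 3.8]{Art69}, it is then the completed local ring of a normal affine surface $W$ over $k$ at a point $w$. We may assume that $W$ is smooth away from $w$.

Let $Y\to W$ be a projective resolution that is an isomorphism away from $w$, and whose reduced exceptional divisor $\Theta$ has simple normal crossings. The intersection form on the components of $\Theta$ is negative definite, so there is an effective divisor $F$ supported on $\Theta$ with $\cO_Y(-F)$ ample. Replacing $F$ by a multiple, we may assume that $H^1(Y,\cO_Y(-F))=0$.

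The obstructions to lifting $Y$, together with the components of $\Theta$, lie in $H^2(Y,T_Y(-\log\Theta))$. This group vanishes, since $W$ is affine and the fibers of $Y\to W$ have dimension at most one. We thus obtain compatible flat lifts $Y_a$ of $Y$ over $V/p^aV$, with relative effective Cartier divisors $F_a$ lifting $F$. Set
\[
R=\varprojlim H^0(Y_a,\cO_{Y_a}).
\]
As in the first paragraph of the proof of Lemma \ref{Algebraize}, $p$ is a nonzerodivisor on $R$, and $R/p^aR$ injects into $H^0(Y_a,\cO_{Y_a})$. In particular, $R$ is $p$-adically complete, and $R/pR\subseteq H^0(Y,\cO_Y)=\cO(W)$.

By the vanishing of $H^1(Y,\cO_Y(-F))$, the transition maps between the modules $H^0(Y_a,\cO(-F_a))$ are surjective. So $R/pR$ contains $k+\fa$, where $\fa=H^0(Y,\cO_Y(-F))$ is an ideal of $\cO(W)$ that is primary to $w$. Hence $\cO(W)$ is finite over $R/pR$. By the Artin--Tate lemma, $R/pR$ is a finitely generated $k$-algebra, and therefore $R$ is Noetherian.

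For a large power $q$ of $p$, every $q$th power in $\cO(W)$ lies in $k+\fa$. The $q$th power map is thus a finite injective homomorphism $\cO(W)\to R/pR$, and it is a homeomorphism on spectra. Let $A$ be the completion of $R$ at the maximal ideal corresponding to $w$. Then $p$ is a nonzerodivisor in $A$, and completing gives a finite injective homomorphism $B\to A/pA$. Since $B$ is reduced, Proposition \ref{Indep}(iii) holds.
\end{proof}

\section{An example that does not lift set-theoretically}\label{SecEx}

\begin{Notation}\label{NotEx}
Let $E$ be a supersingular elliptic curve over $k$. By Deuring's theorem, $\End(E)$ is a maximal order in the quaternion algebra over $\QQ$ ramified at $p$ and $\infty$ \cite[Chapter 42]{Voi21}. Its action on the tangent space, $\gamma\mapsto d\gamma\in k$, has image $\FF_{p^2}$. Choose $\alpha\in\End(E)$ with $d\alpha\notin\FF_p$. Choose $\delta\in\End(E)$ that does not commute with $\alpha$, and set $\beta=\alpha+1+p\delta$. Then $0,1,d\alpha,d\beta$ are distinct, and $\alpha\beta\neq\beta\alpha$.

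Define five homomorphisms $E^2\to E$ by
\[
h_1=z_1,\quad h_2=z_2,\quad h_3=z_2-z_1,\quad h_4=z_2-\alpha z_1,\quad h_5=z_2-\beta z_1.
\]
Their differentials are pairwise independent, so $(h_i,h_j):E^2\to E^2$ is finite \'etale for $i\neq j$.

Let $\nu:C\to E$ be a finite separable morphism from a smooth connected projective curve of genus at least two, and let $\Sigma\subseteq E$ be its branch locus. Choose $t_1,\ldots,t_5\in E(k)$ so that no three of the sets $\{z\in E^2: h_i(z)+t_i\in\Sigma\}$ meet. This can be done one index at a time, since any two of them meet in a finite set. Let $X$ be a connected component of the scheme
\[
\{(z,y_1,\ldots,y_5)\in E^2\times C^5:\ \nu(y_i)=h_i(z)+t_i\text{ for all }i\},
\]
with projections $g:X\to E^2$ and $g_i:X\to C$.
\end{Notation}

\begin{Lemma}\label{Smooth}
The scheme $X$ is a smooth projective surface, and $g$ is finite and surjective.
\end{Lemma}

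\begin{proof}
The morphism $g$ is finite and flat because $\nu$ is, and so it is surjective. At any point of $X$, there are $i\neq j$ such that $\nu$ is \'etale at $y_m$ for all $m\notin\{i,j\}$. Since $(h_i,h_j)$ is \'etale, the morphism $(g_i,g_j):X\to C^2$ is \'etale at that point.
\end{proof}

The following lemma is the linear algebra behind the Castelnuovo--de Franchis theorem.

\begin{Lemma}\label{RankOne}
Let $H'$ be a complex symplectic vector space of dimension at least four. Let $u$ be a linear map from $H'$ to a vector space such that $u(a)\wedge u(b)=0$ whenever $a$ and $b$ are orthogonal. Then $u$ has rank at most one.
\end{Lemma}

\begin{proof}
Suppose that the rank is at least two. If $u(a)\neq0$, then the proper subspace $u^{-1}(\CC u(a))$ contains the hyperplane $a^\perp$, and so equals it. Thus $u$ has rank two, and $a^\perp$ depends only on $u(a)$. Choose a nonzero $b\in\Ker u$. Then $(a+b)^\perp=a^\perp$, so $b$ is a multiple of $a$. This contradicts $u(a)\neq0$.
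\end{proof}

\begin{Prop}\label{NoReal}
The pair $(X,g)$ of Notation \ref{NotEx} has no complex realization.
\end{Prop}

\begin{proof}
Suppose that $Z$ is a realization. We extend scalars from $\QQ_\ell$ to $\CC$ in all cohomology groups. Represent each class in $H^1(Z,\CC)$ as the sum of a holomorphic and an antiholomorphic $1$-form. For $a\in H$, let $u(a)$ and $v(a)$ be the values at a point $\zeta\in Z$ of these two parts of the image of $a$. By Definition \ref{DefReal}(ii), the forms attached to a basis of $N$ have nonzero wedge product. We may therefore choose $\zeta$ so that $u\oplus v$ is injective on $N$.

Let $a,b\in H^1(C)$ have zero cup product. By Definition \ref{DefReal}(i), the product of the images of $g_i^*a$ and $g_i^*b$ has type $(1,1)$. A holomorphic $2$-form on $Z$ with zero cohomology class is zero, and the same holds for antiholomorphic forms. Hence $u(g_i^*a)\wedge u(g_i^*b)=0$, and likewise for $v$. By Lemma \ref{RankOne}, both $u$ and $v$ have rank at most one on $g_i^*H^1(C)$. Translations act trivially on cohomology, so this space contains
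\[
N_i=g^*h_i^*H^1(E).
\]
Thus $u$ and $v$ have rank at most one on each of $N_1,\ldots,N_5$.

Since $N=N_1\oplus N_2$, both $u$ and $v$ have rank at most two on $N$. As $u\oplus v$ is injective on the four-dimensional space $N$, the rank of $u$ is exactly two. So there are linearly independent vectors $\varepsilon_1,\varepsilon_2$ and nonzero linear forms $\tau_1,\tau_2$ on $H^1(E)$ such that $u(g^*h_i^*a)=\tau_i(a)\varepsilon_i$ for $i=1,2$. For $h=z_2-\gamma z_1$, we obtain
\[
u(g^*h^*a)=\tau_2(a)\,\varepsilon_2-\tau_1(\gamma^*a)\,\varepsilon_1.
\]
This has rank at most one only if $\tau_1\circ\gamma^*\in\CC\tau_2$. Taking $\gamma=1$ gives $\CC\tau_1=\CC\tau_2$. Taking $\gamma=\alpha$ and $\gamma=\beta$ then shows that the line $\Ker\tau_1\subseteq H^1(E)$ is stable under $\alpha^*$ and $\beta^*$.

On the other hand, $\alpha$ and $\beta$ do not commute, so they generate $\End(E)\otimes\QQ$ as a $\QQ$-algebra. The algebra $\End(E)\otimes\CC$ is simple of dimension four, so it acts on the two-dimensional space $H^1(E)$ through the full matrix algebra. There is therefore no stable line, which is a contradiction.
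\end{proof}

\begin{Teo}\label{MainLocal}
Let $X$ be as in Notation \ref{NotEx}, and let $B$ be the completed cone of Notation \ref{NotX}. For every $m\geq0$, the normal domain $B[[y_1,\ldots,y_m]]$, of dimension $m+3$, does not lift set-theoretically. Neither does any of its module-finite extension domains. In particular, for any presentation $B=S/P$, no module over $S/pS$ with support $\cV(P)$ lifts to $S$.
\end{Teo}

\begin{proof}
By Theorem \ref{LocalReal} and Proposition \ref{NoReal}, $B$ does not lift set-theoretically. The rest follows from Corollary \ref{Descent} and Proposition \ref{Indep}.
\end{proof}

\begin{Teo}\label{MainGlobal}
Let $X$ be as in Notation \ref{NotEx}. If $\cZ$ is flat and proper over a discrete valuation ring of characteristic zero with residue field $k$, then there is no surjective $k$-morphism $(\cZ_k)_\red\to X$.
\end{Teo}

\begin{proof}
Combine Propositions \ref{GlobalReal} and \ref{NoReal}.
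\end{proof}

\begin{Rem}\label{Compare}
Since $X$ is finite over an abelian variety, a rational map from a smooth variety to $X$ is a morphism. So no smooth proper variety that rationally dominates $X$ can lift, which is the conclusion of \cite[Theorem 1]{vDdB21} for our surface. Theorem \ref{MainGlobal} also shows that, for any embedding $X\subseteq\PP^n_k$, no positive multiple of the cycle $[X]$ is the specialization of an effective cycle of characteristic zero.

It is essential that the morphism in Theorem \ref{MainGlobal} be defined on the whole reduced special fiber. Indeed, $X$ is a component of a complete intersection, and complete intersections lift.
\end{Rem}

\section{Further Questions}

\begin{Question}
Our obstruction comes from the infinite fundamental group of the punctured spectrum. Does a normal complete local domain lift set-theoretically if this group is finite, or if the ring is strongly $F$-regular?
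\end{Question}

\begin{Question}
Hypersurfaces lift. What is the least embedding codimension of a complete local domain that does not lift set-theoretically?
\end{Question}

\begin{Question}
The proof of Theorem \ref{MainLocal} passes through the generic fiber. Is the failure visible at a finite level? That is, for $B=S/P$ as in that theorem, is there an $a$ such that no finitely generated $S/p^aS$-module with support $\cV(P)$ is flat over $V/p^aV$?
\end{Question}

\end{document}
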